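\documentclass[a4paper,11pt,oneside]{article}
\usepackage[T1]{fontenc}
\usepackage{enumerate,amsmath,amsthm,amssymb}

\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ac}{\operatorname{ac}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{Fact}{Fact}
\newtheorem{claim}{Claim}
\newenvironment{Remark}{\begin{trivlist}\item[\hskip\labelsep{\bfseries Remark.}]}{\end{trivlist}}
\newenvironment{notation}{\begin{trivlist}\item[\hskip\labelsep{\bfseries Notations.}]}{\end{trivlist}}

\title{Small solutions and the complexity of the field of $p$-adic numbers}
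\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
In \cite{GV}, D. Grigoriev and N. Vorobjov show that a polynomial system with a real solution has one of singly exponential size, and J. Canny \cite{Canny} decides the existential theory of the reals in polynomial space. We prove both statements for the field $\Qp$. They come from a transfer theorem which handles a whole block of existential quantifiers at singly exponential cost. As an application, sentences with $k\geq2$ blocks of quantifiers over $\Qp$ are decided in level $k$ of the weak exponential hierarchy, and they are hard for level $k-1$.
\end{abstract}

\section{Introduction}

If a system of integer polynomial equations in $n$ variables has a real solution, it has an algebraic one whose degree and logarithmic height are singly exponential in $n$. This is due to D. Grigoriev and N. Vorobjov \cite{GV}. J. Canny \cite{Canny} placed the existential theory of the reals in PSPACE (see \cite{OpenAI} for a recent improvement). Sentences with a fixed number of quantifier alternations are decidable in singly exponential time, see J. Renegar \cite{Renegar}.

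The theory of $\Qp$ is decidable by the work of J. Ax and S. Kochen \cite{AK} and of Yu. Ershov \cite{Ershov}, and P. Cohen \cite{Cohen} gave an explicit procedure. Cylindrical decompositions in the language of A. Macintyre \cite{Mac} were studied by D. Dubhashi \cite{Dubhashi} and L. Egidi \cite{Egidi}. These methods remove one variable at a time and do not give singly exponential bounds. For the existence of a solution in $\Qp$, M. Avenda\~no, A. Ibrahim, J. M. Rojas and K. Rusek \cite{AIRR} record a quadruply exponential bound and contrast it with Canny's theorem. The linear existential theory is in NP, by F. Gu\'epin, C. Haase and J. Worrell \cite{GHW}.

For equations over the compact ring $\Zp$, it is enough to work modulo a power of $p$ (M. Greenberg \cite{Greenberg}, B. Birch and K. McCann \cite{BM}). A. Chistov and M. Karpinski \cite{CK} bound the exponent by a doubly exponential function of $n$; see also \cite{Chistov}. Over the field one must first know how far from the origin to look. Equivalently, one has to deal with inequations. Our first main theorem answers this question. The prime $p$ is fixed throughout.

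{\renewcommand{\thetheorem}{\ref{small}}
\begin{theorem}
There is a constant $c$ with the following property. Let $f_1,\dots,f_s,g\in\Z[X_1,\dots,X_n]$ have degree at most $d$ and coefficients bounded by $2^h$, where $d,h\geq2$. If the system $f_1=\dots=f_s=0$, $g\neq0$ has a solution in $\Qp^n$, then it has one with algebraic coordinates whose degrees and logarithmic heights are at most $2^{(n+\log d+\log h)^c}$. The same bound holds for $|v(x_i)|$ whenever $x_i\neq0$.
\end{theorem}\addtocounter{theorem}{-1}}

The system $px_1=1$, $x_{i+1}=x_i^2$ shows that an exponential is necessary.

There is no critical point method over $\Qp$. Instead, we move a solution along $n$ successive curves, each cut out by the polynomials found at the previous steps, as in A. Khovanskii's use of Rolle's theorem \cite{Khovanskii}. The motion stops at the radius of convergence of the curve, and we need a polynomial of low degree which detects this. It is provided in section \ref{continuation}. A counting argument, in the spirit of Siegel's lemma and of Yu. Nesterenko's zero estimates \cite{Nesterenko}, gives a finite family of polynomials in which each member satisfies a linear differential equation with coefficients \emph{in the same family}. We deduce that the curve can be continued as long as the whole family is almost constant. In section \ref{free} we use this to make the solution algebraic over a tuple which behaves like a tuple of monomials. In section \ref{transfer} we change the valuations of these monomials. This gives a transfer theorem with parameters (Theorem \ref{main}), and Theorem \ref{small} follows.

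The second part of the paper deals with algorithms. Formulas are built from the atoms $f=0$, $v(f)\leq v(g)$ and $P_N(f)$ (``$f$ is an $N$th power''). The integer $N$ is written in binary, and the integer polynomials $f,g$ may be given by straight-line programs. In section \ref{precision} we construct sample points at bounded precision, and in section \ref{existential} we obtain:

{\renewcommand{\thetheorem}{\ref{pspace}}
\begin{theorem}
The existential theory of $\Qp$ is in $\mathrm{PSPACE}$.
\end{theorem}\addtocounter{theorem}{-1}}

Finally, in section \ref{alternation} we turn to $\Sigma_k$-sentences, that is, prenex sentences with $k$ blocks of quantifiers, the first being existential. Let $\Sigma_k^{\mathrm{EXP}}$ be level $k$ of the weak exponential hierarchy, so that $\Sigma_1^{\mathrm{EXP}}=\mathrm{NEXP}$.

{\renewcommand{\thetheorem}{\ref{hierarchy}}
\begin{theorem}
For each $k\geq2$, the set of $\Sigma_k$-sentences true in $\Qp$ belongs to $\Sigma_k^{\mathrm{EXP}}$ and is hard for $\Sigma_{k-1}^{\mathrm{EXP}}$.
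\end{theorem}\addtocounter{theorem}{-1}}

The lower bound is a direct consequence of C. Haase's theorem on Presburger arithmetic \cite{Haase}. We do not close the gap of one level.

\begin{notation}
We write $v$ for the valuation of $\Cp$, $|x|=p^{-v(x)}$ for its absolute value and $\cO$ for its valuation ring. For valuations and exponents, $|\cdot|$ is the ordinary absolute value. For $x\in\Qp^\times$ let $\ac(x)=xp^{-v(x)}$. For $e\geq1$, the equivalence relation $x\approx_e y$ means $x\in y(1+p^e\cO)$; in particular $0$ is equivalent only to itself. For $m\in\Z^r$ put $p^m=(p^{m_1},\dots,p^{m_r})$ and $\|m\|=\max|m_i|$. Divided derivatives are written $F^{[j]}$ or $\partial^{[\beta]}F$. The Gauss norm of $u=\sum u_jt^j$ is $\|u\|_r=\max|u_j|r^j$.

An integer polynomial has \emph{size} at most $s$ if its degree is at most $s$ and the sum of the ordinary absolute values of its coefficients is at most $2^s$. These polynomials form a finite set $\cP_s$. In $\nu$ variables, $\log_2\#\cP_s\leq(3s)^{\nu+1}$.

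Suppose that a statement involves $\nu$ variables and numerical data bounded by $S\geq2$. A quantity is \emph{small} if it is at most $(\nu+\log_2S)^c$, and \emph{moderate} if it is at most $2^{(\nu+\log_2S)^c}$, where $c$ depends only on $p$. The moderate bounds in our statements can be taken of this explicit form. A bounded number of compositions of such bounds is again such a bound. Sums, products and determinants of moderately many polynomials of moderate size have moderate size.
\end{notation}

\section{Zeros of power series and separation of roots}\label{zeros}

We collect four elementary lemmas.

\begin{lemma}\label{avoid}
Let $\varphi_1,\dots,\varphi_q\in\Cp[[t]]$ be nonzero, convergent on $|t|\leq1$, each with at most $D\geq1$ zeros there, counted with multiplicity. Then $\|\varphi_i\|_r\geq r^D\|\varphi_i\|_1$ for $r\leq1$. Moreover, there is an integer $c\in[0,qD]$ such that $|\varphi_i(c)|\geq(qD)^{-D}\|\varphi_i\|_1$ for all $i$.
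\end{lemma}
\begin{proof}
By Weierstrass preparation, $|\varphi_i(t)|=\|\varphi_i\|_1\prod|t-\zeta|$, where $\zeta$ runs over the zeros. This gives the first assertion. Distinct integers of $[0,qD]$ are at $p$-adic distance at least $1/(qD)$. So each of the at most $qD$ zeros is at distance less than $1/(qD)$ from at most one of them, and some integer remains.
\end{proof}

\begin{lemma}\label{annihilator}
Let $g_0,\dots,g_n,Q\in\cP_s$ be polynomials in $X=(X_1,\dots,X_n)$ and $Y$, and let $y$ be a tuple in $\Qp$ with $Q(X,y)\neq0$. There is $R\in\Z[Z_0,\dots,Z_n,Y]$ of moderate size such that $R(Z,y)\neq0$ and $R(g(X,y)/Q(X,y),y)=0$.
\end{lemma}
\begin{proof}
Let $A=((n+2)s)^n+1$. The $A^{n+1}$ polynomials $g^\alpha Q^{(n+1)A-|\alpha|}$ with $0\leq\alpha_i<A$ involve at most $((n+2)sA)^n<A^{n+1}$ monomials in $X$. So they are linearly dependent at $Y=y$. Apply Cramer's rule to a largest minor which does not vanish at $y$.
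\end{proof}

The next lemma plays the role of Thom's lemma in the coding of real algebraic numbers \cite{CR}.

\begin{lemma}\label{thom}
Let $\alpha\neq\beta$ be roots of a nonzero $F\in\Cp[X]$, and let $p^e>\deg F$. Then $F^{[j]}(\alpha)\not\approx_eF^{[j]}(\beta)$ for some $j\geq1$.
\end{lemma}
\begin{proof}
Suppose not. Let $G$ be $F(\alpha+(\beta-\alpha)X)$, scaled to have Gauss norm $1$. Then $G(X+1)\equiv G(X)$ modulo $p^e$. Write $G=G_0W$, where $W$ is monic and has the roots of $G$ lying in $\cO$. Its degree $k$ satisfies $1\leq k<p^e$. The polynomial $G_0$ is a unit of $(\cO/p^e)[X]$. So the monic polynomials $W(X+1)$ and $W(X)$ generate the same ideal of this ring, and are equal there. The coefficient of $X^{k-1}$ gives $p^e\mid k$, a contradiction.
\end{proof}

We say that a function $U$ on a finite set $\Omega$ \emph{marks} $b\in\Omega$ if $|U(b)|\leq1/p$ and $|U(\beta)|\geq p$ for all $\beta\neq b$.

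\begin{lemma}\label{mark}
Let $\#\Omega\leq\rho$, where $\rho\geq2$, and let $b\in\Omega$. Let $q_j:\Omega\to\Cp^\times$ be functions indexed by $j\in\mathbb{F}_2^\lambda$, $\lambda\geq1$. Assume that for each $\beta\neq b$ there is $j$ with $q_j(\beta)\not\approx_eq_j(b)$. Put
$$\kappa=8\lambda\lceil\log_2\rho\rceil,\qquad e'=e+2+\kappa\lceil\log_p(\kappa\rho)\rceil.$$
There are $W_1,\dots,W_\kappa$, each the product of the $q_j$ over a possibly empty affine subspace, with the following property. Whenever $z_l\approx_{e'}W_l(b)$ for all $l$, there is an integer $c\in[0,\kappa\rho]$ such that $b$ is marked by
$$U=p^{1-e'}\sum_{l=1}^\kappa c^l\,(W_l/z_l-1).$$
\end{lemma}
\begin{proof}
Choose $i\in\{2,\dots,\lambda+1\}$ and an affine map $\mathbb{F}_2^\lambda\to\mathbb{F}_2^i$ at random. By the lemma of L. Valiant and V. Vazirani (\cite{VV}, see \cite[Chapter 17]{AB}), its zero set meets a given nonempty set in exactly one point with probability at least $1/(8\lambda)$. If this happens for the set $\{j:q_j(\beta)\not\approx_eq_j(b)\}$, the corresponding product has $W(\beta)\not\approx_eW(b)$. As $\rho(1-1/(8\lambda))^\kappa<1$, some $\kappa$ products deal with all $\beta\neq b$.

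For $\beta\neq b$, the polynomial $\sum_lt^l(W_l(\beta)/z_l-1)$ then has Gauss norm greater than $p^{-e}$. By Lemma \ref{avoid}, all these polynomials have absolute value at least $p^{2-e'}$ at some integer $c\leq\kappa\rho$. For $\beta=b$ the absolute value is at most $p^{-e'}$.
\end{proof}

\section{Continuation of algebraic branches}\label{continuation}

\begin{definition}
Let $g_1,\dots,g_{\nu-1}\in\cP_\delta$ be polynomials in $\nu$ variables, with $\delta\geq2$. Let $\xi(f)$ be the Jacobian determinant of $(g_1,\dots,g_{\nu-1},f)$. Suppose that $Q=\xi(X_i)$ does not vanish at $a\in\Qp^\nu$. The unique $\gamma\in\Qp[[t]]^\nu$ with $\gamma(0)=a$, $\gamma_i=a_i+t$ and $g\circ\gamma=g(a)$ is called a \emph{branch of size $\delta$}. We put
$$\cU_s=\{f\circ\gamma: f\in\cP_s\}\setminus\{0\}.$$
\end{definition}

A branch converges near $0$, and $(f\circ\gamma)'=(\xi(f)/Q)\circ\gamma$. The coefficients of the derivation $\xi$ have size at most $\delta_1=2\nu\delta$. By B\'ezout's inequality, $\gamma$ lies on an irreducible curve of degree at most $\delta^\nu$. So a polynomial of degree at most $s$ induces a function of degree at most $s\delta^\nu$ on this curve. In particular, a nonconstant $u\in\cU_s$ takes each value at most $s\delta^\nu$ times, with multiplicity, on any disc where $\gamma$ converges.

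\begin{Remark}
The coordinates and the Jacobian $Q$ do not detect the radius of convergence. Take $g_1=(X_1-1)((X_1-1)(X_2-1)-X_3)$, $g_2=X_3$, $i=2$ and $a=(1+p^M,1+p^M,p^{2M})$. Then $Q$ is constant on $\gamma$, and the coordinates vary by at most $p^{-M}$ on the disc of convergence. Yet $\gamma$ has a pole on the boundary of that disc. This is why we use all the polynomials of a given size.
\end{Remark}

\begin{lemma}\label{ode}
There are integers $2\leq J\leq s$ with $\delta_1\leq s\leq2^{O(\nu^2)}\delta^{1+3/\nu}$ such that every $u\in\cU_s$ satisfies an equation
\begin{equation}\label{eqode}
P_1u'+P_2u''+\dots+P_Ju^{(J)}=0,\qquad P_j\in\cU_s\cup\{0\}\text{ not all zero}.
\end{equation}
They depend only on $\nu$, $\delta$ and the ideal of integer polynomials vanishing on $\gamma$.
\end{lemma}
\begin{proof}
Let $J=\lceil4^{\nu+2}\delta_1^{1/\nu}\rceil$, $s_0=J^3\delta_1$ and $I=(4\nu+10)(\nu+1)$. Put $\lambda(\sigma)=\log_2(\#\cU_\sigma+1)$, so that $1\leq\lambda(\sigma)\leq(3\sigma)^{\nu+1}$. We claim that
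$$\lambda(4\sigma)<J\lambda(\sigma)\quad\text{for some }\sigma=4^is_0,\ 0\leq i<I.$$
Otherwise $J^I\leq(3\cdot4^Is_0)^{\nu+1}$, hence $4^I\delta_1^{I/\nu}\leq(3s_0)^{\nu+1}$. This is impossible since $3s_0\leq4^{3\nu+10}\delta_1^4$. Take the least such $\sigma$, and put $s=\sigma+1$.

Let $u=f_0\circ\gamma$ with $f_0\in\cP_s$. Then $u^{(j)}=(f_j/Q^{2j})\circ\gamma$, where
$$f_{j+1}=Q\,\xi(f_j)-2jf_j\,\xi(Q).$$
For $j<J$, this step adds at most $2\delta_1$ to the degree, and it multiplies the sum of the absolute values of the coefficients by at most $3\sigma\,2^{2\delta_1}$. So for $j\leq J$ the polynomial $w_j=Q^{2J-2j}f_j$ has size at most $\sigma+1+2J\delta_1+J\log_2(3\sigma)\leq2\sigma$.

It follows that $(P_j)\mapsto\sum_{j=1}^JP_j\cdot(w_j\circ\gamma)$ maps $(\cU_\sigma\cup\{0\})^J$ to $\cU_{4\sigma}\cup\{0\}$. By the choice of $\sigma$, this map is not injective. The difference of two tuples with the same image gives \eqref{eqode}.
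\end{proof}

We will use the following result of B. Dwork, P. Robba and A. van der Poorten \cite{DR,DP}, in the form given in \cite[Section 4]{BB}.

\begin{Fact}
Let $F\in\Cp[t,Z]$ have degree at most $D$ in $Z$. Suppose that the resultant of $F$ and $\partial F/\partial Z$ with respect to $Z$ has no zero in $|t-t_0|<\rho$. Then the roots of $F$ in $\Cp[[t-t_0]]$ converge for $|t-t_0|<\rho/(Dp)$.
\end{Fact}

\begin{theorem}\label{extend}
Let $\gamma$ be a branch of size $\delta$, and let $s$ be as in Lemma \ref{ode}. Assume that $u(0)\neq0$ for all $u\in\cU_s$. Let $r\in p^\Z$ be such that $\gamma$ converges on $|t|\leq r$ but not on $|t|\leq pr$. Then
$$V(r):=\max_{u\in\cU_s}\|u/u(0)-1\|_r\ \geq\ p^{-E},$$
where $E$ is moderate in terms of $\nu$ and $\delta$.
\end{theorem}
\begin{proof}
Write $\cU=\cU_s$ and put
$$D=s\delta^\nu,\quad c=\lceil\log_pD\rceil+2,\quad\varepsilon=p^{-c-2},\quad\Theta=2J(c+2),\quad\theta=\varepsilon^{2J}=p^{-\Theta}.$$
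We may assume that $V(r)\leq\theta$.

We first choose a scale at which each equation \eqref{eqode} has one dominant coefficient. Let $A$ be the number of distinct values of $v(u(0))$, $u\in\cU$. If $A$ polynomials of $\cP_s$ have distinct finite valuations at $a$, their $2^A$ subset sums are distinct. Therefore $2^A\leq(3A2^s)^{(s+1)^\nu}$, and $A$ is moderate. There are at most $A^2J$ numbers of the form $(v(P(0))-v(\tilde P(0)))/i$ with $P,\tilde P\in\cU$ and $1\leq i<J$. So we can choose $\rho=p^jr$, with $1\leq j\leq2\Theta A^2J+1$, such that the following holds: if $\pi\in p^\Z$ has $|\pi|=p^{-c}\rho$, then $v(\pi)$ is at distance at least $\Theta$ from all these numbers.

The field $\mathbb{F}=\Cp(\gamma)$ has degree at most $D$ over $\Cp(t)$. Consider the resultants attached to the minimal polynomials of the coordinates of $\gamma$. Since the residue field is infinite, there is $t_0$ with $|t_0|=\rho$ such that none of them vanishes in $|t-t_0|<\rho$. Then there are $[\mathbb{F}:\Cp(t)]$ embeddings $\sigma$ of $\mathbb{F}$ in $\Cp((t-t_0))$ over $\Cp(t)$. They commute with $d/dt$. By the Fact, each $\sigma\gamma$ converges on the disc $B=\{|t-t_0|\leq|\pi|\}$. Call $\sigma$ \emph{good} if $\sigma\gamma$ converges on $|t-t_0|\leq\rho$, which is the disc $|t|\leq\rho$.

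\begin{claim}\label{good}
If $\|\sigma u/u(0)-1\|_B\leq\theta$ for all $u\in\cU$, then $\sigma$ is good.
\end{claim}
\begin{proof}
Write $t=t_0+\pi\tau$ and $\partial=d/d\tau$. For $j\geq1$ let
$$a_j=\max_{u\in\cU}\|\partial^j\sigma u\|_B/|u(0)|.$$
The operator $\partial$ does not increase $\|\cdot\|_B$, so $\theta\geq a_1\geq a_2\geq\cdots$.

Fix $u\in\cU$. Equation \eqref{eqode} becomes $\sum_j\pi^{-j}\sigma P_j\cdot\partial^j\sigma u=0$. By the choice of $\pi$, one of the numbers $|\pi^{-j}P_j(0)|$, say that of index $j_0$, exceeds the others by a factor at least $1/\theta$. After division by $\pi^{-j_0}P_{j_0}(0)$ we get
$$\partial^{j_0}\sigma u=\sum_{j=1}^J\eta_j\,\partial^j\sigma u,\qquad\|\eta_j\|_B\leq\theta,\qquad\|\partial^i\eta_j\|_B\leq a_i\quad(i\geq1).$$
Differentiate $M\geq1$ times, and use $1\leq j,j_0\leq J$. As $u$ is arbitrary,
$$a_{M+J}\leq\max\Big(\theta a_{M+1},\ \max_{1\leq i\leq M}a_ia_{M+1-i}\Big).$$
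The inequality $a_j\leq\varepsilon^{j+J}$ holds for $j\leq J$, and by this recursion it holds for all $j$. So the coefficient of $\tau^j$ in $\sigma u$ is at most $(p\varepsilon)^j|u(0)|$ in absolute value, and $\sigma u$ converges for $|\tau|\leq p^c$. The nonzero coordinates of $\gamma$ belong to $\cU$, so $\sigma$ is good.
\end{proof}

It remains to compare the branches $\sigma\gamma$ with $\gamma$ itself. Let $z=\sum_{u\in\cU}c_u(u/u(0)-1)$ with $c_u\in\cO$. If the residues of the $c_u$ avoid finitely many proper subspaces, then
$$\|\sigma z\|_B=\max_u\|\sigma u/u(0)-1\|_B\quad\text{for all }\sigma.$$
Inside these residue classes we can arrange that $z$ is nonconstant and generates $\mathbb{F}$ over $\Cp(t)$. We have $\|z\|_r\leq V(r)$. By Claim \ref{good}, $\|\sigma z\|_B>\theta$ if $\sigma$ is not good.

Let $F\in\Cp[t,Z]$ be irreducible with $F(t,z)=0$. Its degree in $t$ is at most $D$, and $F(t,0)\neq0$. Write $F=GH$ with $H=\prod_{\sigma\text{ good}}(Z-\sigma z)$. As $H$ is monic, the coefficients of $G=\sum G_iZ^i$ and of $H$ converge on $|t|\leq\rho$. If $z=\sigma z$ near $t=0$ for a good $\sigma$, then $\gamma=\sigma\gamma$ there, since $z$ is a generator. This contradicts the hypothesis on $r$. Hence $G(t,z)=0$ on $|t|\leq r$.

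For each of the discs $|t|\leq r$, $B$ and $|t|\leq\rho$, consider the multiplicative norm $N_*(G)=\max_i\|G_i\|_*\theta^i$. We have $N_\rho(F)\leq p^{cD}N_B(F)$ and $N_\rho(H)\geq N_B(H)$. Therefore $N_\rho(G)\leq p^{cD}N_B(G)$. All roots of $G$ have norm greater than $\theta$ on $B$, so $N_B(G)=\|G_0\|_B$. Finally $G_0$ divides $F(t,0)$, so it has at most $D$ zeros, and $\|G_0\|_\rho\leq(\rho/r)^D\|G_0\|_r$ by Lemma \ref{avoid}. Altogether,
$$N_r(G)\leq N_\rho(G)\leq(p^c\rho/r)^D\|G_0\|_r.$$
On the other hand, $G(t,z)=0$ and $\|z\|_r\leq V(r)\leq\theta$ give $\|G_0\|_r\leq N_r(G)V(r)/\theta$. So $V(r)\geq\theta(p^c\rho/r)^{-D}$, and $E=\Theta+D(c+2\Theta A^2J+1)$ is a moderate bound as required.
\end{proof}

\section{Free tuples and reduction to algebraic points}\label{free}

\begin{definition}
Let $y,z$ be tuples in $\Qp$, the entries of $z$ being nonzero. We say that $z$ is \emph{$(B,E)$-free over $y$} if, for all $h=\sum_\alpha h_\alpha(Y)Z^\alpha\in\cP_B$,
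$$|h(y,z)|\geq p^{-E}\max_\alpha|h_\alpha(y)z^\alpha|.$$
\end{definition}

The empty tuple is $(B,0)$-free. Freeness is preserved if each $z_i$ is replaced by some $z_i'\approx_{E+1}z_i$.

\begin{lemma}\label{addfree}
Let $z$ be $(B,E)$-free over $y$. Let $u\in\Qp[[t]]$ converge on $|t|\leq r\in p^\Z$ and take each value at most $D$ times there. Assume that $u(0)\neq0$ and $p^{-E_1}\leq\|u/u(0)-1\|_r<1$. Then $(z,u(t_1))$ is $(B,E+E_2)$-free over $y$ for all $t_1$ in a nonempty open subset of $\{t\in\Qp:|t|\leq r\}$. Here $E_2$ is moderate in terms of $B,D,E_1$ and the number of variables.
\end{lemma}
\begin{proof}
Let $\mathcal{Z}$ be the set of roots of the nonzero polynomials $h(y,z,T)$, $h\in\cP_B$. Then $\log\#\mathcal{Z}$ is moderate. We have $\|u-\zeta\|_r\geq p^{-E_1}|u(0)|$ for every $\zeta$. By Lemma \ref{avoid}, there are $t_1$ and a moderate $E_3$ such that $\omega=u(t_1)$ satisfies $|\omega-\zeta|\geq p^{-E_3}|\omega|$ for all $\zeta\in\mathcal{Z}$. This condition on $t_1$ is open, and it implies $|\omega-\zeta|\geq p^{-E_3}\max(|\omega|,|\zeta|)$. Factoring $h(y,z,T)=\sum_jh_j(y,z)T^j$, we get
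$$|h(y,z,\omega)|\geq p^{-BE_3}\max_j|h_j(y,z)\omega^j|.$$
As $h_j\in\cP_B$, we can take $E_2=BE_3$.
\end{proof}

\begin{prop}\label{algebraic}
Given $n,\ell,S$, there is a moderate $D$ with the following property. For each $B\geq D$ there is $E$, moderate in terms of $n+\ell$ and $B$, such that for all $a\in\Qp^n$ and $y\in\Qp^\ell$ we can find $b,z\in\Qp^n$ and $F_1,\dots,F_n\in\cP_D$ with:
\begin{enumerate}[(a)]
\item $f(b,y)\approx_Sf(a,y)$ for all $f\in\cP_S$;
\item $z$ is $(B,E)$-free over $y$;
\item $F_i(X_i,y,z)$ is a nonzero polynomial in $X_i$ which vanishes at $b_i$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\nu=n+\ell$, and let $\cF$ be the set of $f\in\cP_S$ with $f(X,y)\neq0$. Assume first that no $f\in\cF$ vanishes at $(a,y)$. For $k=0,\dots,n$ we construct a point $b$ satisfying (a), and polynomials $g_1,\dots,g_k\in\cP_{\delta_k}$, such that:
\begin{itemize}
\item $\det(\partial g_i/\partial X_j)_{i,j\leq k}$ does not vanish at $(b,y)$;
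\item $(g_1(b,y),\dots,g_k(b,y))$ is $(B,E_k)$-free over $y$.
\end{itemize}
For $k=0$ take $b=a$ and $\delta_0=S$.

Let $k<n$. Let $\gamma$ be the branch through $(b,y)$, with parameter $X_{k+1}$, on which $g_1,\dots,g_k$, $X_{k+2},\dots,X_n$ and $Y$ are constant. Its Jacobian $Q$ is the above determinant, up to sign. Take $s$ from Lemma \ref{ode}. Move $b$ slightly along $\gamma$, so that no element of $\cU_s$ vanishes at the base point. This preserves $s$ and the properties of $b$.

Let $r\in p^\Z$ be largest such that $\gamma$ converges on $|t|\leq r$ and $V(r)\leq p^{-S}$. It exists because $V(r)$ tends to $0$ with $r$, and $V(r)\geq r/|b_{k+1}|$. If $\gamma$ converges on $|t|\leq pr$, then
$$V(r)\geq p^{-s\delta_k^\nu}V(pr)>p^{-S-s\delta_k^\nu}$$
by Lemma \ref{avoid}. Otherwise Theorem \ref{extend} applies. In both cases there is $g_{k+1}\in\cP_s$ such that $u=g_{k+1}\circ\gamma$ satisfies the hypotheses of Lemma \ref{addfree} with moderate constants.

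Take $t_1$ from that lemma with $u'(t_1)\neq0$, and replace $(b,y)$ by $\gamma(t_1)$. Since $V(r)\leq p^{-S}$, property (a) is preserved and $Q$ remains nonzero. The new determinant is $\pm Q(\gamma(t_1))u'(t_1)\neq0$. This completes the step, with
$$\delta_{k+1}=2^{O(\nu^2)}\delta_k^{1+3/\nu}.$$
As $(1+3/\nu)^n$ is bounded, $\log\delta_n=O(\nu^3+\log S)$. So $\delta_n$ is moderate and independent of $B$, and $E=E_n$ is moderate.

Put $z=g(b,y)$. By Lemma \ref{annihilator}, there are $R_i(X_i,Y,Z)$ of moderate size $D\geq S$ with $R_i(X_i,y,Z)\neq0$ and $R_i(X_i,y,g(X,y))=0$. As $B\geq D$, freeness gives $R_i(X_i,y,z)\neq0$. So we can take $F_i=R_i$.

Now let $a$ be arbitrary. Choose points $a^j\to a$ at which no $f\in\cF$ vanishes, and let $b^j,z^j$ be given by the first case. The $b^j$ are bounded, by (a). After passing to a subsequence, we may assume that:
\begin{itemize}
\item the $R_i$ do not depend on $j$;
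\item $b^j\to b$, and $\ac(z^j)\to w\in(\Zp^\times)^n$;
\item for all exponents $\alpha,\tilde\alpha$ of degree at most $D$, the sequence $(\alpha-\tilde\alpha)\cdot v(z^j)$ is constant or tends to $\pm\infty$.
\end{itemize}
Property (a) passes to the limit, also when $f(a,y)=0$. Put $z_i=p^{v(z_i^{j_0})}w_i$, with $j_0$ so large that $z_i\approx_{E+1}z_i^{j_0}$ for all $i$. Then (b) holds.

Write $R_i=\sum R_{i\alpha}(X_i,Y)Z^\alpha$, and consider only the $\alpha$ with $R_{i\alpha}(X_i,y)\neq0$. Choose $\alpha_0$ among them so that all the sequences $(\alpha-\alpha_0)\cdot v(z^j)$ are bounded below. Let $F_i$ be the sum of the terms for which this sequence is constant. Divide $R_i(b_i^j,y,z^j)=0$ by $(z^j)^{\alpha_0}$ and let $j\to\infty$. We obtain $F_i(b_i,y,z)=0$. By (b), $F_i(X_i,y,z)\neq0$.
\end{proof}

\section{Transfer of solutions}\label{transfer}

\begin{definition}
For tuples $w,w'$ in $\Qp$ of the same length, we write $w\sim_{S,N}w'$ if the following hold for all $f,g\in\cP_S$:
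\begin{enumerate}
\item for all integers $|c|\leq SN$, we have $v(f(w))\leq v(g(w))+c$ if and only if $v(f(w'))\leq v(g(w'))+c$;
\item if $f(w)\neq0$, then $v(f(w))\equiv v(f(w'))\pmod N$ and $\ac f(w)\equiv\ac f(w')\pmod{p^S}$.
\end{enumerate}
We denote by $h_S(w)$ the maximum of $|v(f(w))|$ over the $f\in\cP_S$ with $f(w)\neq0$.
\end{definition}

Taking $f=0$ in the first condition shows that the same elements of $\cP_S$ vanish at $w$ and $w'$. The relation $\sim_{S,N}$ is an equivalence relation. It becomes finer when $S$ increases or $N$ is replaced by a multiple. We will extend it first to algebraic points and then to free tuples.

\begin{definition}
A \emph{description} consists of integer polynomials $F_i(X_i,W)$, $1\leq i\leq n$, of positive degree in $X_i$, and of a quotient $U=U_1(X,W)/U_0(W)$ of integer polynomials. Its size is the largest of their sizes.

Suppose that $U_0$ and the leading coefficients of the $F_i$ do not vanish at a tuple $w$ in $\Qp$. Let $\Omega$ be the family of $n$-tuples of roots of the $F_i(X_i,w)$, counted with multiplicity. If $U(\cdot,w)$ marks a member $b$ of $\Omega$, we say that the description is \emph{valid at $w$} and \emph{describes $b$}.
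\end{definition}

A described point is fixed by the Galois group of $\Qp$, so it lies in $\Qp^n$.

Let $\rho=\prod\deg_{X_i}F_i=\#\Omega$. After inverting $U_0$ and the leading coefficients, the quotient of $\Z[W,X]$ by the $F_i$ is free of rank $\rho$ over the localized ring $\Z[W]$. For $q$ in this quotient, take the characteristic polynomial of multiplication by $q$ and clear denominators. We get $\chi_q\in\Z[T,W]$, and the roots of $\chi_q(T,w)$ are the $q(\beta,w)$, $\beta\in\Omega$. In particular, validity can be read from the Newton polygon of $\chi_U$.

For $f(X,W)\in\cP_S$, put $H=1-U^S$ and $\chi_j=\chi_{fH^j}$ for $0\leq j\leq2\rho$. These polynomials have moderate size and can be computed in moderate time.

\begin{lemma}\label{evaluate}
Suppose that $b$ is described at $w$.
\begin{enumerate}[(a)]
\item A number $\mu\in\Q$ is the valuation of a root of every $\chi_j(T,w)$ if and only if $\mu=v(f(b,w))$.
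\item In this case, some $\chi_j(T,w)=\sum c_i(w)T^i$ has exactly one root, with multiplicity, of valuation in $(\mu-S,\mu+S)$. For any such $j$, let $i$ be the number of roots of valuation greater than $\mu$. Then $f(b,w)\approx_S-c_i(w)/c_{i+1}(w)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We omit $w$. We have $H(b)\approx_S1$, and $v(H(\beta))\leq-S$ for $\beta\neq b$. The roots of $\chi_j$ have valuations $v(f(\beta))+jv(H(\beta))$. If $\mu$ occurs for all $j$, then two values of $j$ give the same $\beta$, which forces $\beta=b$. The converse in (a) is clear.

Each $\beta\neq b$ gives a valuation in $(\mu-S,\mu+S)$ for at most two values of $j$. So for some $j$ the only root in this range is $f(b)H(b)^j$. For such $j$, the elementary symmetric functions which give $c_i$ and $c_{i+1}$ each have one term exceeding the others by a factor at least $p^S$. The quotient of these two terms is this root.
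\end{proof}

\begin{lemma}\label{transferalg}
Given a description of size $D$ and an integer $S$, there is a moderate $B$, depending only on $D$, $S$ and the number of variables, with the following property. If it describes $b$ at $w$, and $w\sim_{B,N}w'$, then it describes a point $b'$ at $w'$, and $(b,w)\sim_{S,N}(b',w')$.
\end{lemma}
\begin{proof}
The valuations of the nonzero roots of $\sum c_iT^i$ are numbers $(v(c_i)-v(c_k))/(k-i)$. The pairs $(i,k)$ which occur are determined by the vanishing of the coefficients and by comparisons between valuations of monomials in them. Comparisons between valuations of roots of two polynomials, shifted by an integer of absolute value at most $S$, have the same form.

For $\chi_U$ and the $\chi_j$, all these monomials have moderate size. So, for a moderate $B$, the description is valid at $w'$, and Lemma \ref{evaluate} has the same outcome at $w$ and $w'$. That is, for each $f\in\cP_S$, either $f(b,w)=f(b',w')=0$, or the same quotient $-c_i/c_{i+1}$ gives both values up to $\approx_S$. The lemma follows when $\cP_B$ also contains the products of two such coefficients.
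\end{proof}

For free tuples we need the proximity theorem of W. Cook, A. Gerards, A. Schrijver and \'E. Tardos \cite{CGST}. Integer solutions which depend affinely on the parameters are used in the same way for Presburger arithmetic in \cite{HKMMZ}.

\begin{Fact}
Let $A$ be an integer matrix with $r$ columns whose minors are at most $\Delta$ in absolute value. If a rational polyhedron $\{x:Ax\leq\beta\}$ contains an integer point, then each of its vertices is within $r\Delta$, in the maximum norm, of one of its integer points.
\end{Fact}

\begin{lemma}\label{transferfree}
Let $z\in\Qp^r$ be $(B,E)$-free over $y$, and let $N\geq1$. There are $S'$, moderate in terms of $B$, $E$ and the number of variables only, and an integer $1\leq k\leq S'$ with the following property. If $y'\sim_{S',kN}y$, then $(y,z)\sim_{B,N}(y',z')$ for some $z'$ with $z_i'=u_ip^{m_i'}$, where $1\leq u_i<p^{E+B}$ are integers and $\|m'\|\leq S'(N+h_B(y'))$.
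\end{lemma}
\begin{proof}
Let $m=v(z)$. A \emph{term} is a pair $(f,\alpha)$ with $f\in\cP_B$, $f(y)\neq0$ and $\alpha\in\mathbb{N}^r$, $|\alpha|\leq B$. Its weight is $\tau=v(f(y))+\alpha\cdot m$. Put $C=BN+E+B$. Collect all the true inequalities $\tau\leq\tilde\tau+c$ between weights of terms, where $c$ is an integer with $|c|\leq C+1$. They form a system $Am\leq\beta(y)$, each entry of $\beta(y)$ being of the form $v(\tilde f(y))-v(f(y))+c$. The minors of $A$ are bounded by $\Delta=(rB)^r$.

The polyhedron of solutions lies in an orthant, so it has a vertex $A_I^{-1}\beta_I(y)$, where $A_I$ is an invertible square submatrix. Put $k=|\det A_I|$. The Fact, applied to the lattice $m+N\Z^r$, gives a solution
$$m^0=A_I^{-1}\beta_I(y)+d,\qquad m^0\equiv m\pmod N,\qquad\|d\|\leq r\Delta N.$$
Let $y'\sim_{S',kN}y$ and put $m'=A_I^{-1}\beta_I(y')+d$. Since $\beta(y')\equiv\beta(y)$ modulo $kN$, the vector $m'$ is integral and $m'\equiv m$ modulo $N$. It has the required norm. After multiplication by $k$, each inequality of $Am^0\leq\beta(y)$ takes the form $v(f(y))\leq v(g(y))+c$, with $f,g$ of moderate size and $|c|/N$ moderate. So $Am'\leq\beta(y')$ for a suitable $S'$.

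Let $\tau'$ denote the weights computed from $y'$ and $m'$. For $|c|\leq C$ we now have $\tau\leq\tilde\tau+c$ if and only if $\tau'\leq\tilde\tau'+c$. Also $\tau\equiv\tau'$ modulo $N$.

Choose $u_i\equiv\ac(z_i)$ modulo $p^{E+B}$, and take $S'\geq E+B$. Let $h=\sum h_\alpha Z^\alpha\in\cP_B$. If all $h_\alpha(y)$ vanish, then $h(y,z)=h(y',z')=0$. Otherwise let $\tau_0$ be the least weight of a term $(h_\alpha,\alpha)$, and $\tau_0'$ the new weight of the same term. Comparing term by term gives
$$p^{-\tau_0}h(y,z)\equiv p^{-\tau_0'}h(y',z')\pmod{p^{E+B}}.$$
By freeness, the left side has a valuation $e_h\in[0,E]$. So $v(h(y,z))=\tau_0+e_h$ and $v(h(y',z'))=\tau_0'+e_h$, and the angular components agree modulo $p^B$. This proves that $(y,z)\sim_{B,N}(y',z')$.
\end{proof}

\begin{theorem}\label{main}
Given $n,\ell,S$, there is a moderate $S'\geq S$ with the following property. Let $a\in\Qp^n$, $y\in\Qp^\ell$ and $N\geq1$. There is $1\leq k\leq S'$ such that, for every $y'\sim_{S',kN}y$, some $a'\in\Qp^n$ satisfies
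$$(a',y')\sim_{S,N}(a,y).$$
Moreover, $a'$ has a description of size at most $S'$ at $(y',p^m)$, for some $m\in\Z^r$ with $r\leq\log_2S'$ and $\|m\|\leq S'(N+h_{S'}(y'))$.
\end{theorem}
\begin{proof}
Take $D,b,z,F_i$ from Proposition \ref{algebraic}, for a value of $B$ to be fixed below. Delete from $F_i$ the leading coefficients which vanish at $(y,z)$, and replace $F_i$ by a suitable divided derivative. Then $b_i$ is a simple root of $F_i(X_i,y,z)$. Let $\Omega$ be the family of tuples of roots, and let $e$ be least with $p^e>D$. By Lemma \ref{thom}, each other member of $\Omega$ is distinguished from $b$, up to $\approx_e$, by one of the polynomials $F_i^{[j]}(X_i,y,z)$.

Use Lemma \ref{addfree}, with $u=p^M(1+pt)$ and $M$ large, to append an entry $z_{n+1}$ to $z$. We take $M$ to exceed by at least $e$ the valuation of every nonzero value of the $F_i^{[j]}$ on $\Omega$. Then the functions $F_i^{[j]}+z_{n+1}$ have no zero on $\Omega$ and still distinguish $b$. Pad this family with the constant $1$, and apply Lemma \ref{mark}. It gives a small number of products $W_l$. By Lemma \ref{addfree} with $u=W_l(b)(1+p^{e'}t)$, we append further entries $z_{n+1+l}\approx_{e'}W_l(b)$.

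The $F_i$ and the function $U$ of Lemma \ref{mark} now describe $b$ at $(y,z)$. The length of $z$ is small and the size of the description is moderate. These two bounds do not depend on $B$. So we can fix a moderate $B\geq D$ for which Lemma \ref{transferalg} applies. Then $z$ is $(B,E)$-free over $y$ with $E$ moderate.

Lemma \ref{transferfree} gives $k$ and, for each $y'$, a tuple $z'$. Lemma \ref{transferalg} gives a point $a'$ described at $(y',z')$ with $(a',y')\sim_{S,N}(b,y)\sim_{S,N}(a,y)$. Finally, the integers $u_i$ can be absorbed in the description.
\end{proof}

Note that if $g\in\cP_s$, then $g(p^m)$ is a rational number bounded by $2^sp^{s\|m\|}$, with denominator dividing $p^{s\|m\|}$. Hence
\begin{equation}\label{sparse}
h_s(p^m)\leq s(1+\|m\|).
\end{equation}
We can now prove the first main theorem.

\begin{theorem}\label{small}
There is a constant $c$ with the following property. Let $f_1,\dots,f_s,g\in\Z[X_1,\dots,X_n]$ have degree at most $d$ and coefficients bounded by $2^h$, where $d,h\geq2$. If the system $f_1=\dots=f_s=0$, $g\neq0$ has a solution in $\Qp^n$, then it has one with algebraic coordinates whose degrees and logarithmic heights are at most $2^{(n+\log d+\log h)^c}$. The same bound holds for $|v(x_i)|$ whenever $x_i\neq0$.
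\end{theorem}
\begin{proof}
The polynomials have size at most $S=h+nd$. Apply Theorem \ref{main} to a solution, with $\ell=0$ and $N=1$. For the empty tuple, $h_{S'}\leq S'$. So we get a solution described at $p^m$, with $\|m\|$ moderate. Its coordinates are roots of the nonzero polynomials $F_i(X_i,p^m)$. After clearing denominators, these are integer polynomials of moderate size.
\end{proof}

\section{Sample points at bounded precision}\label{precision}

The polynomials $g_i$ of section \ref{free} range over a doubly exponential set, so we cannot search through them. However, once valuations are bounded, only congruences modulo a moderate power of $p$ remain. For these we give an explicit list of sample points. As in \cite{Cohen}, they are located by means of derivatives. The point is to bound the orders of these derivatives in advance.

Fix $a\in\Zp^n$. We view rational functions over $\Q$ which are regular at $a$ as formal series in $X-a$. A series is \emph{integral} if its coefficients are in $\Zp$. It is \emph{integral to order $J$} if this holds in total degree at most $J$.

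\begin{definition}
Let $\cG$ be a finite set of such functions, containing $X_1,\dots,X_n$. We say that $\cG$ is \emph{$(J,c)$-determined} if the following holds for every tuple of variables $w$ and every $\psi\in\Zp[[w]]^n$ with $\psi(0)=a$: if all $G\circ\psi$, $G\in\cG$, are integral to order $J$, then all $G\circ\psi(p^cw)$ are integral.

We consider formal coordinates at $a$ of the form $t_i=p^{-e_i}(y_i-y_i(a))$, with $y_i\in\cG$. The integers $e_i$ are their \emph{exponents}. They form a \emph{chart} if every $G\in\cG$ is an integral series in $t$.
\end{definition}

A chart remains a chart if its exponents are increased. A $(J,c)$-determined set remains so if $J$ is increased.

\begin{lemma}\label{thicken}
Let $\cG$ be $(J,c)$-determined, and let $t$ be coordinates as above with $0\leq e_i\leq J-c-1$. Let $\psi$ be integral with $\psi(0)=a$. Assume that $(\partial_t^{[\beta]}G)\circ\psi$ is integral to order $J$ for all $G\in\cG$ and $|\beta|\leq J$. Then
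$$p^{(c+1)|\beta|}\,(\partial_t^{[\beta]}G)\circ\psi(p^{c+1}w)$$
is integral for all $G\in\cG$ and all $\beta$.
\end{lemma}
\begin{proof}
Define $\Psi(w,u)$ by $t\circ\Psi=t\circ\psi(w)+u$. Then
$$G\circ\Psi=\sum_\beta(\partial_t^{[\beta]}G)\circ\psi(w)\,u^\beta$$
is integral to order $J$. Let $\tilde\Psi$ be the sum of $\psi$ and of the terms of $\Psi-\psi$ of degree at most $J$. It is integral, it agrees with $\Psi$ to order $J$, and $\tilde\Psi(w,0)=\psi(w)$. So all $G\circ\tilde\Psi(p^cw,p^cu)$ are integral.

Put $\pi=p^{c+1}$ and
$$\varphi(w,u)=\pi^{-1}\big(t\circ\tilde\Psi(\pi w,\pi u)-t\circ\tilde\Psi(\pi w,0)\big).$$
Then $\varphi=u$ to order $J$. A coefficient of $\varphi_i$ of degree $d>J$ has valuation at least $d-e_i-c-1\geq0$. Hence $(w,u)\mapsto(w,\varphi)$ has an integral formal inverse. As $\tilde\Psi(\pi w,\pi u)=\Psi(\pi w,\pi\varphi)$, the series $G\circ\Psi(\pi w,\pi u)$ are integral.
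\end{proof}

Taking $\psi=a$ gives the following special case: if all $G$ are integral to order $J$ in $t$, then adding $c+1$ to the exponents produces a chart.

We say that an object of moderate length is \emph{computable in small space} if each of its bits is. Iterated sums and products of rational matrices, determinants, solutions of linear systems and polynomial gcds are computable in polylogarithmic space \cite{BGH}. So is arithmetic on dense polynomials. A composition of a small number of such operations on data of moderate length is computable in small space, by recomputing intermediate bits when they are needed.

\begin{prop}\label{sample}
Let $\cF\subseteq\cP_S$ be a set of at most $S$ polynomials in $n$ variables, and let $e\geq1$, $p^e\leq S$. We can compute in small space a list of moderately many nonzero polynomials in $\Z[T]$, of moderate size, with the following property. For each $a\in\Zp^n$ there is $b\in\Zp^n$, whose coordinates are roots of polynomials of the list, such that
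$$f(b)\equiv f(a)\pmod{p^{\mu_f+e}}\quad\text{for all }f\in\cF,\qquad\mu_f=\min(v(f(a)),S).$$
\end{prop}
\begin{proof}
Fix $a$. For $k=0,\dots,n$ we construct a $(J_k,2k+1)$-determined set $\cG_k$ and elements $y_1,\dots,y_k\in\cG_k$. After renumbering the variables, the functions $y_1,\dots,y_k,X_{k+1},\dots,X_n$ will give a chart for $\cG_k$. Its first $k$ exponents equal $s_k$ and the others equal $\mu_k$, with $0\leq s_k,\mu_k\leq J_k$. We call these the exponents $(s_k,\mu_k)$.

Let $\cG_0$ consist of the $X_i$ and the $p^{-\mu_f}f$. For integral $\psi$, the series $p^SG\circ\psi$ are integral. So we can take $J_0=\mu_0=S$ and $s_0=0$.

Let $k<n$. Put $c=2k+1$, $J=J_k+s_k+c+1$ and $\tilde J=(c+3)J$. Let $\mu$ be least such that all elements of $\cG_k$ are integral to order $J$ for the exponents $(s_k,\mu)$. Then $0\leq\mu\leq\mu_k$, since $X_n\in\cG_k$. Let $t$ be the coordinates with exponents $(s_k+c+2,\mu+c+2)$. By Lemma \ref{thicken}, each $G=\sum G_\beta t^\beta$ in $\cG_k$ has $v(G_\beta)\geq|\beta|$.

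Split an exponent as $\beta=(\beta',\beta'')$, with $\beta'$ of length $k$, and put
$$\omega(\beta)=(c+2)|\beta'|+(c+3)|\beta''|.$$
By the minimality of $\mu$, some $G\in\cG_k$ has a coefficient with $|\beta|\leq J$ and $v(G_\beta)<\omega(\beta)$. Fix this $G$. Among all $\beta$ with $v(G_\beta)<\omega(\beta)$, choose one with $v(G_\beta)$ least. Then $|\beta|\leq v(G_\beta)<\tilde J$. Also $\beta''\neq0$, because the exponents $(s_k,\mu_k)$ give a chart. Renumber so that $\beta_{k+1}>0$, and let $\beta^-$ be $\beta$ with this entry lowered by one.

For every $\alpha\geq\beta^-$ we have $v(G_\alpha)\geq v(G_\beta)-c-3$. Indeed, if $v(G_\alpha)<\omega(\alpha)$, this follows from the choice of $\beta$. Otherwise it follows from $\omega(\alpha)\geq\omega(\beta)-c-3$. Therefore
$$y_{k+1}=p^{c+3-v(G_\beta)}\,\partial_t^{[\beta^-]}G$$
is integral in $t$. Its coefficient of $t_{k+1}$ has valuation $\lambda=c+3+v(\beta_{k+1})\leq c+3+\log_p\tilde J$.

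Let $\cG_{k+1}$ consist of $y_{k+1}$ and of all divided derivatives in $t$, of order at most $\tilde J$, of elements of $\cG_k$. It contains $\cG_k$, and $t$ is a chart for it. Put $J_{k+1}=(c+2)\tilde J$. Suppose that $\psi$ is integral, $\psi(0)=a$, and all $G'\circ\psi$ with $G'\in\cG_{k+1}$ are integral to order $J_{k+1}$. By Lemma \ref{thicken}, applied with $\tilde J$, the series $p^{J_{k+1}}G'\circ\psi(p^{c+1}w)$ are integral. Hence so are the $G'\circ\psi(p^{c+2}w)$. Thus $\cG_{k+1}$ is $(J_{k+1},c+2)$-determined.

Substitute $t_{k+1}=p^\lambda\tilde t_{k+1}$ and $t_i=p^{2\lambda}\tilde t_i$ for $i\neq k+1$. Then $p^{-2\lambda}(y_{k+1}-y_{k+1}(a))$ is integral in $\tilde t$, and its coefficient of $\tilde t_{k+1}$ is a unit. So it can replace $\tilde t_{k+1}$ as a coordinate. We obtain the required chart, with
$$s_{k+1}=s_k+c+2+2\lambda,\qquad\mu_{k+1}=\mu+c+2+2\lambda.$$
Both are at most $J_{k+1}$. This completes the construction. We have $J_{k+1}=O(n^2J_k)$ and $s_{k+1}-s_k=O(n+\log J_n)$. So $J_n$ is moderate and $s=s_n$ is small.

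Let $X=\Psi(t)$ be the inverse of the last chart $t_i=p^{-s}(y_i-y_i(a))$. For any $t^0\in p^e\Zp^n$, the point $b=\Psi(t^0)$ satisfies $G(b)\equiv G(a)$ modulo $p^e$ for $G\in\cG_0$. These are the congruences of the statement.

\begin{claim}\label{list}
The tuple $(y_1,\dots,y_n)$ belongs to a list which does not depend on $a$ and is computable in small space. The list has moderately many members, which are tuples of quotients of polynomials of moderate size.
\end{claim}
\begin{proof}
Each $y_{k+1}$ has the form $p^jD_k\cdots D_0f$. Here $f$ is a variable or belongs to $\cF$, $|j|$ is moderate, and $D_i$ is a divided derivative of order at most $J_n$ in the coordinates $y_1,\dots,y_i,X_{i+1},\dots,X_n$. These data and the order of the variables are specified by a small number of bits. We go through all of them, discarding those for which a Jacobian vanishes identically.

At level $i$ we apply the operators $D_i$ needed for $y_{i+1},\dots,y_n$. Suppose that the at most $2n$ functions at hand have numerators and a common denominator of size at most $\sigma$. By Cramer's rule, each partial derivative at this level is a polynomial vector field divided by a Jacobian, both of size $O(n\sigma)$. Numerators of iterated derivatives satisfy a linear recursion, as in Lemma \ref{ode}, so they are given by iterated matrix products. Their size is at most $(nJ_n)^{O(1)}\sigma$. There are $n$ levels, so the final size is moderate and the space used is small.
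\end{proof}

For each tuple of Claim \ref{list}, compute nonzero integer polynomials $R_i(Z,T)$ of moderate size with $R_i(y_1,\dots,y_n,X_i)=0$, as in Lemma \ref{annihilator}. Let $A$ bound their degrees. Our list consists of the nonzero polynomials $R_i(\zeta,T)$, where $\zeta$ is an integer point of $[0,(nA+1)p^{s+e})^n$.

For the tuple attached to $a$, the points $\zeta\equiv y(a)$ modulo $p^{s+e}$ form a grid of side $nA+1$. Choose a nonzero coefficient in $\Z[Z]$ of each $R_i$. Their product has degree at most $nA$, so it is nonzero at some $\zeta$ of the grid. Put $t^0=p^{-s}(\zeta-y(a))$. The identity $R_i(y(a)+p^st,\Psi_i(t))=0$ shows that $b_i=\Psi_i(t^0)$ is a root of $R_i(\zeta,T)$.
\end{proof}

\begin{lemma}\label{roots}
Let $F\in\Z[T]$ be nonzero of size at most $S$. We can compute in small space a list of moderately many rational numbers such that each root of $F$ in $\Zp$ is congruent modulo $p^S$ to one of them.
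\end{lemma}
\begin{proof}
Replace $F$ by its squarefree part, and let $\Omega$ be its set of roots. The numbers $\beta$ and $F^{[j]}(\beta)$, for $\beta\in\Omega$, are roots of nonzero integer polynomials of moderate size. So the nonzero ones have valuation in $[-M,M]$, with $M$ moderate. Let $e$ be least with $p^e>S$.

Let $\alpha\in\Omega\cap\Zp$. By Lemma \ref{thom}, Lemma \ref{mark} applies to $\alpha$ and the functions $F^{[j]}+p^{M+e}$. We may take $z_l=u_lp^{m_l}$, with $|m_l|$ moderate and $1\leq u_l<p^{e'}$. As $\kappa$ and $e'$ are small, the polynomial $U\in\Q[T]$ which marks $\alpha$ is specified by a small number of bits. With $H=1-U^{S+M}$ we have
$$\sum_{\beta\in\Omega}\beta/H(\beta)\equiv\alpha\pmod{p^S}.$$
The left side is the trace of $T/H$ in $\Q[T]/(F)$. We list this trace for all choices of the bits for which $H$ is invertible.
\end{proof}

\section{The existential theory}\label{existential}

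We need to know that a good approximate solution guarantees an exact one. This is another consequence of the transfer theorem.

\begin{lemma}\label{exact}
Given $n$ and $S$, there is a moderate $M>S$ with the following property. Let $\cF\subseteq\cP_S$ contain the variables, and let $b\in\Qp^n$. Assume that each $f\in\cF$ has either $|v(f(b))|\leq S$ or $v(f(b))\geq M$. Then there is $a\in\Qp^n$ with $f(a)\approx_Sf(b)$ in the first case and $f(a)=0$ in the second.
\end{lemma}
\begin{proof}
Take $S'$ from Theorem \ref{main} with $\ell=1$, and put $M=3S'^2$. Let $k\leq S'$ be attached to $b$, $y=p^M$ and $N=1$. If $g\in\cP_{S'}$ has lowest term $cY^i$, then $v(c)\leq S'$ and $g(p^{M'})\approx_{S'}cp^{iM'}$ for all $M'\geq M$. As $M>S'+S'k$, it follows that $p^{M'}\sim_{S',k}p^M$ whenever $M'\geq M$ and $M'\equiv M$ modulo $k$.

For each such $M'$ we get a point $b'$ with $f(b')\approx_Sf(b)$ in the first case and $v(f(b'))\geq M'$ in the second. These points are bounded. Let $a$ be a limit point as $M'\to\infty$.
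\end{proof}

\begin{theorem}\label{pspace}
The existential theory of $\Qp$ is in $\mathrm{PSPACE}$.
\end{theorem}
\begin{proof}
Let $\exists X\,\phi(X)$ be a sentence of length $L$, with $\phi$ quantifier-free. Let $\cF$ consist of the variables and of the polynomials of $\phi$. Let $N$ be the product of the indices of its power predicates, and put $e=2v(N)+1$. There is $S=2^{O(L)}$ with $\cF\subseteq\cP_S$ and $\#\cF,N,p^e\leq S$. So ``small'' now means polynomial in $L$.

The elements of $1+p^e\Zp$ are $N$th powers. Hence the truth of $\phi(a)$ depends only on the classes of the $f(a)$, $f\in\cF$, under $\approx_e$. It is also invariant under $\sim_{S,N}$.

If the sentence is true, Theorem \ref{main} gives a solution $a$ described at $p^m$, with $\|m\|$ moderate. By Lemma \ref{evaluate} and \eqref{sparse}, there is a moderate $S_1\geq S$, known in advance, such that $|v(f(a))|\leq S_1$ whenever $f\in\cF$ and $f(a)\neq0$. Take $M$ from Lemma \ref{exact} for $S_1$. Call $b\in\Q^n$ \emph{accepting} if:
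\begin{itemize}
\item each $f\in\cF$ has $|v(f(b))|\leq S_1$ or $v(f(b))\geq M$;
\item $\phi(b)$ holds when the values of the second kind are replaced by $0$.
\end{itemize}
By Lemma \ref{exact}, the existence of an accepting point implies that the sentence is true.

Apply Proposition \ref{sample} to the integer polynomials $p^{SS_1}f(p^{-S_1}X)$, $f\in\cF$, with a moderate size parameter $S_2\geq M+SS_1$. By Lemma \ref{roots}, compute a list of rational numbers which contains approximations modulo $p^{S_2+e}$ of all roots in $\Zp$ of the resulting polynomials. If the sentence is true, the proposition applies to $p^{S_1}a\in\Zp^n$. It shows that $p^{-S_1}b^*$ is accepting for some $n$-tuple $b^*$ from the list.

There are moderately many such tuples. Each is computed and tested in small space: one finds valuations by divisibility tests, and power residues modulo $p^e$ by exhaustive search.
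\end{proof}

\section{Application: sentences with a bounded number of alternations}\label{alternation}

Recall that $\Sigma_k^{\mathrm{EXP}}$ is the class decided by alternating machines in time $2^{L^{O(1)}}$, with $k$ alternating phases of which the first is existential. We bound the quantifiers by a back-and-forth argument, following the method of J. Ferrante and C. Rackoff \cite{FR}. In this section the constants may depend on $k$.

A \emph{tower} is a sequence of at most $k$ descriptions and integer vectors $m^i$, written in binary, such that the $i$th description describes a point $b^i$ at $(b^1,\dots,b^{i-1},p^{m^i})$. Let $m$ be the concatenation of the $m^i$. The numbers $p^m$ may be too long to be written down.

\begin{lemma}\label{tower}
Consider a tower of descriptions of size at most $S$, and let $f\in\cP_S$. We can decide whether $x=f(b^1,b^2,\dots,p^m)$ is zero. If it is not, we can compute $v(x)$ and $\ac(x)$ modulo $p^S$, and $|v(x)|\leq C(1+\|m\|)$. Here $C$ is moderate, and the time is polynomial in $C$ and $\log(2+\|m\|)$. Within the same bound we can test whether given data form a tower.
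\end{lemma}
\begin{proof}
Lemma \ref{evaluate} reduces these questions to the same questions for moderately many polynomials of moderate size which do not involve the last point. The validity of the last description reduces to them too, through $\chi_U$. After at most $k$ steps we are left with sums $\sum c_ip^{e_i}$, with integers $c_i$ and with $e_i$ in binary. Then \eqref{sparse} gives the bound on $v(x)$.

Such sums are easy to evaluate (compare \cite{BF}). Sort the exponents, and cut the sum at each gap longer than $\log_2\sum|c_i|$ plus the required precision, where $|c_i|$ is the ordinary absolute value. Each piece can be computed exactly, after factoring out a power of $p$. The first nonzero piece gives the valuation and the angular component.
\end{proof}

\begin{theorem}\label{hierarchy}
For each $k\geq2$, the set of $\Sigma_k$-sentences true in $\Qp$ belongs to $\Sigma_k^{\mathrm{EXP}}$ and is hard for $\Sigma_{k-1}^{\mathrm{EXP}}$.
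\end{theorem}
\begin{proof}
Let $\exists X^1\forall X^2\cdots\phi(X^1,\dots,X^k)$ have length $L$. Let $\phi_i(X^1,\dots,X^i)$ be obtained by removing the first $i$ blocks of quantifiers. Take $S_k=S$ and $N_k=N$ as in the proof of Theorem \ref{pspace}. Going down, let $S_{i-1}$ be the number $S'$ which Theorem \ref{main} attaches to $S_i$, with unknowns $X^i$ and parameters $X^1,\dots,X^{i-1}$. Put $N_{i-1}=S_{i-1}!\,N_i$. All $S_i$ and $\log N_i$ are at most $2^{L^{O(1)}}$.

The formula $\phi_k$ is invariant under $\sim_{S_k,N_k}$. By Theorem \ref{main} and descending induction, each $\phi_i$ is invariant under $\sim_{S_i,N_i}$.

Let $C$ be given by Lemma \ref{tower} for the size $S_0$ and for $L+k\log_2S_0$ variables. Put $M_0=0$ and $M_i=S_{i-1}(N_i+C(1+M_{i-1}))$. Then $\log M_k\leq2^{L^{O(1)}}$. Let $y=(b^1,\dots,b^{i-1})$ come from a tower of size at most $S_0$, with each $m^j$ of length at most $\log_2S_0$ and norm at most $M_{i-1}$. Then $h_{S_0}(y)\leq C(1+M_{i-1})$. Apply Theorem \ref{main} with $y'=y$. If $\phi_i(y,X^i)$ has a solution, it has one with a description of size at most $S_{i-1}$ at $(y,p^{m^i})$, where $m^i$ has length at most $\log_2S_0$ and $\|m^i\|\leq M_i$. The same holds for $\neg\phi_i$.

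The machine therefore works as follows. In phase $i$ it chooses such a description and such a vector $m^i$, existentially or universally according to the quantifier. If the description is not valid, it rejects in an existential phase and accepts in a universal one. At the end it evaluates $\phi$ by Lemma \ref{tower}. The running time is $2^{L^{O(1)}}$.

For the lower bound, the $\Sigma_k$-fragment of Presburger arithmetic is complete for $\Sigma_{k-1}^{\mathrm{EXP}}$ when $k\geq2$ \cite{Haase}. Represent a natural number $m_i$ by any $x_i\neq0$ with $v(x_i)=m_i\geq0$. An inequality $c+\sum a_im_i\leq c'+\sum a_i'm_i$ with natural coefficients becomes
$$v\Big(p^c\prod x_i^{a_i}\Big)\leq v\Big(p^{c'}\prod x_i^{a_i'}\Big).$$
The two monomials have short straight-line programs, and the restrictions on the $x_i$ are quantifier-free. This is a polynomial-time reduction which preserves the quantifier prefix.
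\end{proof}

\begin{Remark}
For every fixed number of alternations, the theory of $\Qp$ is thus decidable in singly exponential space. Unless $\mathrm{EXP}=\mathrm{NEXP}$, the singly exponential time bound of \cite{Renegar} has no $p$-adic analogue, already for two blocks of quantifiers.
\end{Remark}

\end{document}
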